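\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{equation}{theorem}

\def\phi{\varphi}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\fraka{\mathfrak a}
\def\CC{\mathbb C}
\def\NN{\mathbb N}
\def\PP{\mathbb P}
\def\rd{\,\mathrm{d}}
\def\ddc{\mathrm{dd}^c}
\def\dist{\operatorname{dist}}
\def\mult{\operatorname{mult}}
\def\Lim{\operatorname{Lim}}

\begin{document}
\title{Flat endomorphisms and equidistribution of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dinh and Sibony conjectured that the iterated preimages of a subvariety under an endomorphism of $\PP^k$ are equidistributed, provided the subvariety meets the totally invariant sets properly. We prove this for all curves and surfaces, which settles the conjecture on $\PP^3$ and $\PP^4$. We also prove it for subvarieties of arbitrary dimension that avoid the totally invariant sets of codimension at least two.
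\end{abstract}
\maketitle

\section{Introduction}

We work over $\CC$. Let $R=\CC[x_0,\dots,x_k]$, and let $\phi$ be a $\CC$-algebra endomorphism of $R$ sending the variables to a system of parameters consisting of forms of degree $d\ge2$. Then $\phi$ is flat, and it defines a finite morphism $f\colon\PP^k\to\PP^k$. If $\omega$ is the Fubini-Study form of mass one, the \emph{Green current} of $f$ is
\[
T=\lim_{n\to\infty}d^{-n}(f^n)^*\omega\,.
\]
For a homogeneous ideal $\fraka$ defining a subscheme $H$ of pure codimension $p$, the ideal $\phi^n(\fraka)R$ defines the preimage $H_n=f^{-n}(H)$, of degree $d^{pn}\deg H$. We write $[H_n]$ for the current of integration over its cycle.

A closed set $E$ is \emph{totally invariant} if $f^{-1}(E)=E$. We call the irreducible components of such sets, $\PP^k$ included, \emph{special} varieties, and we say that $H$ is \emph{admissible} if its intersection with each special variety $E$ is empty or has codimension $p$ in $E$. Dinh and Sibony proposed the following:

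\begin{conjecture}\cite[Conjecture~1.4]{DS08}\label{conj}
If $H$ is an admissible subvariety of $\PP^k$ of pure codimension $p\ge1$, then
\[
\lim_{n\to\infty}d^{-pn}[H_n]=(\deg H)\,T^p\,.
\]
\end{conjecture}

Some hypothesis is needed, since the preimages of a subvariety of a totally invariant set never leave that set. The content of the conjecture is that no other obstruction exists, however badly $f$ may be ramified.

The case $p=k$ is due to Briend and Duval \cite{BD} and to Dinh and Sibony \cite{DS03}. The case $p=1$ is \cite[Theorem~1.1]{DS08}; for $k=2$, see also \cite{FS,FJ}. For $1<p<k$, the results known to us place conditions of another kind on $H$ or on $f$. Russakovskii and Shiffman \cite{RS} treat linear spaces outside a pluripolar subset of the Grassmannian. Dinh and Sibony \cite{DS09} treat a Zariski open set of endomorphisms, whose iterates have small multiplicities. Ahn's theorem \cite{Ahn} applies to every $f$, but $H$ must avoid an invariant set on which the multiplicities of the iterates are large. That set need not be totally invariant, and it cannot be avoided if its dimension is at least $p$. For the maps $x_i\mapsto x_i^d$, see Babaee \cite{Ba}. The following consequence of Theorem~\ref{thm:main} holds for all $f$:

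\begin{theorem}\label{thm:intro}
Conjecture~\ref{conj} is true in each of the following cases:
\begin{enumerate}
\item $k\le4$;
\item $\dim H\le2$;
\item $H$ is disjoint from the special varieties of codimension at least two.
\end{enumerate}
\end{theorem}

By (3), the conjecture also holds, for all $k$ and $p$, if every proper special variety of $f$ is a point or a hypersurface.

\begin{remark}
In the paper \cite{SW} of Singh and Walther, an arbitrary flat endomorphism takes the place of the Frobenius map, and the ideals $\phi^n(\fraka)R$ take the place of Frobenius powers. Their ideals define totally invariant sets, whereas ours lie at the opposite extreme. In their key lemma, a chain condition forces a sequence of modules to stabilize, and purity shows that it was stable from the outset. A similar pattern appears here, with measures in place of local cohomology modules. The splitting of $\phi^n$ by the trace puts a probability measure on each fiber of $f^n$, and the chain condition shows that these measures can accumulate only on special varieties (Lemma~\ref{lem:chain}). It follows that $H_m$ has multiplicity $o(d^m)$ at most points of each fiber. Near such points, the sheets of $H_n$ barely move when $\fraka$ is perturbed (\S\,\ref{sec:criterion}). In \S\,\ref{sec:large} we show that the remaining points account for little of the volume of $H_n$.
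\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj} in full for $k\ge5$. The case left open is that in which $p\ge2$, $\dim H\ge3$, and $H$ meets the closure of the set of wild points of Definition~\ref{def:wild}. We also obtain no rate of convergence.
\end{remark}

\section{Flat endomorphisms and their fibers}\label{sec:fibers}

There are only finitely many special varieties \cite[\S\,4]{DS08}, and they are the same for $f$ and for its iterates. Until the proof of Theorem~\ref{thm:main}, we replace $f$ by an iterate and assume that each of them is totally invariant.

Set $\omega_n=d^{-n}(f^n)^*\omega$. Then $\omega_n=\omega+\ddc g_n$, where the functions $g_n$ are smooth and converge uniformly, and $\omega_n^p$ converges to $T^p$. For a form $s$ of degree $e$, set $\|s\|(x)=|s(x)|/|x|^e$; the operator $\ddc$ is normalized so that $\ddc\log\|s\|=[s=0]-e\omega$. Distances are chordal, and $\dist(x,\emptyset)=1$. The letter $C$ denotes positive constants that do not depend on $n$. Complete intersections carry their scheme structure, and $\mult_x$ is the multiplicity of the associated cycle at $x$.

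\begin{definition}
The \emph{local degree} $\deg_xf^n$ is the length at $x$ of the fiber of $f^n$ through $x$. For $y\in\PP^k$, set
\[
\mu_{y,n}=d^{-kn}\sum_{f^n(x)=y}(\deg_xf^n)\,\delta_x\,.
\]
\end{definition}

By flatness, these are probability measures; integration against them is the normalized trace, which splits $\mathcal O\to f^n_*\mathcal O$. Local degrees are multiplicative, so
\[
f_*\mu_{y,n+1}=\mu_{y,n}\qquad\text{ and }\qquad\mu_{y,m+n}=\int\mu_{z,n}\rd\mu_{y,m}(z)\,.
\]
If $E$ is special of codimension $c$, then $f|_E$ has degree $d^{k-c}$. Hence $\deg_xf=d^c$ on a dense Zariski open subset of $E$, and $\deg_xf\ge d^c$ on all of $E$.

\begin{definition}\label{def:wild}
Let $c(y)$ be the largest codimension of a special variety containing $y$. The point $y$ is \emph{wild} if $c(y)\ge2$ and the sequence
\[
d^{-m(c(y)+1)}\max_{f^m(x)=y}\deg_xf^m
\]
does not tend to zero.
\end{definition}

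Since $c(f(y))=c(y)$, the image of a wild point is wild.

The next lemma is a form of equidistribution in the Zariski topology; general results of this kind are due to Gignac \cite{Gi}.

\begin{lemma}\label{lem:chain}
Let $E$ be a special variety of codimension $c(y)$ containing $y$, and let $Y_0\subsetneq E$ be Zariski closed. Then
\[
\lim_{m\to\infty}\frac1m\sum_{j=1}^m\mu_{y,j}(Y_0)=0\,.
\]
\end{lemma}

\begin{proof}
Suppose not. Taking the limit of the averages $\frac1m\sum_j\mu_{y,j}(A)$ along a suitable nonprincipal ultrafilter, we get a finitely additive probability measure $\pi$ with $\pi(Y_0)>0$ and $\pi(f^{-1}(A))=\pi(A)$ for all sets $A$. Let $w<\dim E$ be the least dimension of an irreducible subvariety of positive measure. Distinct irreducible subvarieties of dimension $w$ meet in null sets, so those of greatest measure form a nonempty finite family. Since $\pi(f(Y))\ge\pi(Y)$, this family is stable under $f$.

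Let $Y$ be a member of the family. The function $z\mapsto\mu_{z,1}(Y)$ vanishes off $f(Y)$, and has a constant value $\theta$ on a dense open subset of $f(Y)$. As $\mu_{y,j+1}(Y)$ is the integral of this function against $\mu_{y,j}$, we have $\pi(Y)=\theta\,\pi(f(Y))$, and so $\theta=1$. By flatness, each component of $f^{-1}(f(Y))$ dominates $f(Y)$; therefore $f^{-1}(f(Y))=Y$.

Consequently a periodic member $Y$ of the family is special. It contains an iterated preimage of $y$ since $\pi(Y)>0$, and hence contains $y$. This contradicts the definition of $c(y)$.
\end{proof}

\begin{lemma}\label{lem:mult}
Let $H$ be an admissible complete intersection, and let $y\in H$. Then there is a constant $i_y$ such that
\begin{equation}\label{eq:mult}
\mult_xH_m\le i_y\,d^{-mc(y)}\deg_xf^m\qquad\text{ for all }m\ge0\text{ and }x\in f^{-m}(y)\,.
\end{equation}
Moreover, $\mu_{y,m}\{x:\mult_xH_m>d^{m/2}\}$ tends to zero as $m\to\infty$.
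\end{lemma}

\begin{proof}
Let $E$ be as in Lemma~\ref{lem:chain}, and set $c=c(y)$. By admissibility, there is an irreducible analytic germ $Y\subseteq E$ at $y$, of dimension $p$, with $Y\cap H=\{y\}$. Let $i_y$ be the intersection multiplicity of $Y$ and $H$. Take a component $Y'$ of the germ of $f^{-m}(Y)$ at $x$. It has dimension $p$ and lies in $E$, so $f^m$ has local degree at least $d^{mc}$ at each of its points. Hence $Y'\to Y$ has degree at most $d^{-mc}\deg_xf^m$. The intersection multiplicity of $Y'$ and $H_m$ is $i_y$ times this degree, and it is at least $\mult_xH_m$, see \cite[\S\,12]{Ch}. This proves \eqref{eq:mult}.

Choose a closed set $Y_0\subsetneq E$ such that $f$ has local degree $d^c$ on $E\smallsetminus Y_0$. Then $\mult_xH_m\le i_yd^{kN(x)}$, where $N(x)$ counts the indices $0\le j<m$ with $f^j(x)\in Y_0$. By Lemma~\ref{lem:chain} we have $\int N\rd\mu_{y,m}=o(m)$, and Markov's inequality completes the proof.
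\end{proof}

Let $J_n$ be the norm of the Jacobian determinant of $f^n$ in the Fubini-Study metric. If $Z_n$ is the ramification divisor of $f^n$, then the Poincar\'e-Lelong formula reads
\[
\ddc\log J_n=[Z_n]-(k+1)(d^n\omega_n-\omega)\,.
\]
The count of inverse branches in the following proof is that of Briend and Duval \cite{BD}, which goes back to Lyubich in dimension one.

\begin{lemma}\label{lem:branches}
If $c(y)=0$, then
\[
\lim_{m\to\infty}\ \limsup_{n\to\infty}\ \mu_{y,n}\{\log J_{n-m}<-d^{n-m}\}=0\,.
\]
\end{lemma}

\begin{proof}
Set $V_j=f^j(Z_1)$. Given $\eta>0$, choose $l\ge1$ with $\deg V_1\sum_{j\ge l}d^{-j}<\eta$, and set $V=V_1\cup\dots\cup V_l$. We claim that
\begin{equation}\label{eq:branches}
\limsup_{n\to\infty}\mu_{y',n}\{\log J_n<-n^4\}\le\eta\qquad\text{ for all }y'\notin V\,.
\end{equation}
This suffices. Indeed, Lemma~\ref{lem:chain} gives $m_0$ with $\mu_{y,m_0}(V)<\eta$, and for $m\ge m_0$ we have $J_{n-m}\ge(\sup J_{m-m_0})^{-1}J_{n-m_0}$. So the upper limit in the statement is at most $2\eta$ for $m\ge m_0$.

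Let $\lambda=\sup\log J_1-\log J_1\ge0$. As the $g_j$ are uniformly bounded, the Chern-Levine-Nirenberg inequality bounds
\[
\int\Big(\int\lambda\rd\mu_{z,j}\Big)\,\omega^k(z)=\int\lambda\,\omega_j^k
\]
independently of $j$. Hence, for almost all $z$, the integrals $\int\lambda\rd\mu_{z,j}$ with $j\ge1$ are finite and $O(j^2)$; in particular, such a point $z$ lies in no $V_j$. Choose such a $z\neq y'$ near $y'$, and, in the line $\Lambda$ joining them, a small disc $\Delta$ that contains both points and misses $V$.

Call a holomorphic section $\gamma\colon\Delta\to\PP^k$ of $f^j$ a \emph{branch of order $j$} if $J_j\circ\gamma$ has no zeros. Distinct branches of order $j$ have disjoint images, and a branch whose image misses $V_1$ lifts to $d^k$ branches of order $j+1$. If $j<l$, all the images miss $V_1$. For any $j$, at most $d^{(k-1)j}\deg V_1$ of them meet $V_1$, by B\'ezout's theorem applied to the curve $f^{-j}(\Lambda)$, which has no component in $V_1$. So there are at least $(1-\eta)d^{kn}$ branches of order $n$.

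Let $\gamma$ be one of these, and let $\vartheta$ be a bounded potential for $\omega$ on $\Delta$. The function
\[
\log J_n\circ\gamma+(k+1)\big(g_n\circ\gamma+(1-d^{-n})\vartheta\big)
\]
is harmonic and at most $Cn$. Harnack's inequality gives, with $C$ independent of $\gamma$,
\[
-\log J_n(\gamma(y'))\le C\Big(n+\sum_{i=0}^{n-1}\lambda\big(f^i(\gamma(z))\big)\Big)\,.
\]
The sum of the right hand sides over all $\gamma$ is $O(n^3d^{kn})$. Thus only $O(d^{kn}/n)$ of them exceed $n^4$, which proves \eqref{eq:branches}.
\end{proof}

\section{The defect of a current}\label{sec:defect}

From now on, $1\le p\le k$ and $r=k-p$. We refer to \cite[Chapter~III]{De} for the basic theory of positive currents, and we use two further results.

\begin{remark}\label{rem:currents}
Let $S$ be a positive closed $(p,p)$-current of mass one on $\PP^k$.

(1) Pull-back by $f$ extends from smooth forms to a continuous linear operator on positive closed currents, and it agrees with flat pull-back on cycles \cite{DS07}. We set $S_n=d^{-pn}(f^n)^*S$; this again has mass one. If $\alpha^1,\dots,\alpha^r$ are positive closed $(1,1)$-currents of mass one with continuous potentials, then approximation by smooth forms gives
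\begin{equation}\label{eq:fiber}
S_n\wedge\alpha^1_n\wedge\dots\wedge\alpha^r_n=\int\mu_{y,n}\rd(S\wedge\alpha^1\wedge\dots\wedge\alpha^r)(y)\,.
\end{equation}

(2) There is a negative $(p-1,p-1)$-current $U$ with $\ddc U=S-\omega^p$, whose mass is at most a constant $C_0$ depending only on $k$, see \cite[Theorem~2.3.1]{DS09}.
\end{remark}

\begin{definition}
Set $\Psi_n^r=g_n\sum_{i=0}^r\omega_n^i\wedge\omega^{r-i}$, so that $\ddc\Psi^r_n=\omega_n^{r+1}-\omega^{r+1}$. The \emph{$n$-th defect} of $S$ is
\[
D_n(S)=\la S_n-\omega_n^p\,,\,\Psi_n^r\ra\,,
\]
and $S$ is \emph{diffuse} if $D_n(S)$ tends to zero. For an effective cycle $G$, these terms refer to the current $[G]/\deg G$.
\end{definition}

The defect is affine in $S$, and is bounded independently of $n$ and $S$. The next lemma is a version of the extremality of $T^p$ proved in \cite{DS09}.

\begin{lemma}\label{lem:defect}
We have $D_n(S)\ge-C_0d^{-n}$. If $S$ is diffuse, then $S_n$ converges to $T^p$. If an effective cycle is diffuse, then so are its components.
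\end{lemma}

\begin{proof}
Let $\psi$ be a real smooth $(r,r)$-form such that $\omega^{r+1}\pm\ddc\psi$ are strongly positive; every real test form is a multiple of such a form. All the assertions follow from the inequality
\[
|\la S_n-\omega_n^p,\psi\ra|\le D_n(S)+C_0d^{-n}\,.
\]
To prove it, we may regularize $S$ and $U$ by averaging over the unitary group, and so assume that they are smooth. The form $U'=d^{-pn}(f^n)^*U$ is negative, and satisfies $\ddc U'=S_n-\omega_n^p$ and $\la U',\omega_n^{r+1}\ra=d^{-n}\la U,\omega^{r+1}\ra$. Hence
\[
|\la U',\ddc\psi\ra|\le-\la U',\omega^{r+1}\ra=D_n(S)-\la U',\omega_n^{r+1}\ra\le D_n(S)+C_0d^{-n}\,.\qedhere
\]
\end{proof}

Until Theorem~\ref{thm:main}, we let $H$ be an admissible complete intersection defined by forms $h_1,\dots,h_p$, and we set
\[
S=[H]/\deg H\qquad\text{ and }\qquad\sigma_n=S_n\wedge\omega^r\,.
\]
Thus $\sigma_n$ is the normalized volume measure of $H_n$.

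\begin{lemma}\label{lem:slice}
Suppose $r\ge1$. Let $s$ be a form of degree $e\ge1$ that vanishes on no component of $H$, and let $G=H\cap\{s=0\}$. Then
\begin{equation}\label{eq:slice}
\frac1{ed^n}\int\log\|s\|\circ f^n\rd\sigma_n=D_n(S\wedge\omega)-D_n(G)+\frac1{ed^n}\int\log\|s\|\rd\sigma_0\,.
\end{equation}
If $G$ is diffuse, then so is $S\wedge\omega$, and the left hand side tends to zero.
\end{lemma}

\begin{proof}
Let $u=(ed^n)^{-1}\log\|s\|\circ f^n$. Then $\ddc(uS_n)=[G_n]/\deg G_n-S_n\wedge\omega_n$. Pairing with $\Psi_n^{r-1}$ gives
\[
D_n(G)-D_n(S\wedge\omega)=\int u\,S_n\wedge(\omega_n^r-\omega^r)\,,
\]
and \eqref{eq:slice} follows from \eqref{eq:fiber}. For the last assertion, scale $s$ so that $\|s\|\le1$. The left hand side of \eqref{eq:slice} is then nonpositive, while $D_n(S\wedge\omega)\ge-C_0d^{-n}$.
\end{proof}

\begin{lemma}\label{lem:jac}
For each $\eta>0$, there exists $K$ such that, for all large $m$,
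\[
\limsup_{n\to\infty}\sigma_n\{\log J_{n-m}\le-Kd^{n-m}\}\le\eta\,.
\]
\end{lemma}

\begin{proof}
Let $K\ge2$, $M=Kd^{n-m}/2$, and $u=\log J_{n-m}$. The continuous function
\[
\chi=\big(\max(u,-M)-\max(u,-2M)\big)/M
\]
takes values in $[0,1]$, equals $1$ where $u\le-2M$, and vanishes where $u\ge-M$. Since $\ddc u\ge-(k+1)d^{n-m}\omega_{n-m}$, the current $\ddc\chi$ is a difference of two positive closed currents of mass $2(k+1)/K$ with continuous potentials. We have $\omega^r-\omega_n^r=-\ddc\Psi_n^{r-1}$, this being zero if $r=0$. Integration by parts and \eqref{eq:fiber} yield
\[
\int\chi\rd\sigma_n\le\int\mu_{y,n}\{u<-d^{n-m}\}\rd\sigma_0(y)+C/K\,,
\]
with $C$ depending only on $f$. By admissibility, $c(y)=0$ for $\sigma_0$-almost all $y$. Take $K>2C/\eta$, and apply Lemma~\ref{lem:branches}, Fatou's lemma, and dominated convergence.
\end{proof}

\section{A convergence criterion}\label{sec:criterion}

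Fix integers $\kappa_m\ge d^{m/2}$ with $\kappa_m=o(d^m)$, and consider the Zariski closed sets
\[
B_m=\{x\in H_m:\mult_xH_m>\kappa_m\}\,.
\]
We write $\|h\|=\max_i\|h_i\|$. We shall use \L ojasiewicz's inequality: if $\alpha,\beta\ge0$ are continuous semialgebraic functions on $\PP^k$, and $\alpha$ vanishes wherever $\beta$ does, then $\alpha^a\le C\beta$ for some $a\ge1$. We also use the fact that a semialgebraic function of $t>0$ is $O(t^{-a})$ near zero for some $a$. For both, see \cite[\S\,2.6]{BCR}. The local part of the next lemma is standard.

\begin{lemma}\label{lem:loj}
For each $m$, there exist $a\ge1$ and $C$ such that
\[
\dist(z,H_m)^{\kappa_m}\dist(z,B_m)^a\le C\,\|h\|(f^m(z))\qquad\text{ for all }z\in\PP^k\,.
\]
\end{lemma}

\begin{proof}
Let $\theta=\dist(-,H_m)^{\kappa_m}/(\|h\|\circ f^m)$, extended by zero on $H_m$. It is enough to show that $\theta$ is bounded near each $x\in H_m\smallsetminus B_m$, for then the supremum of $\theta$ on $\{\dist(-,B_m)\ge t\}$ is a finite semialgebraic function of $t$.

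Let $u=(u_1,\dots,u_p)$ be the local equations of $H_m$ at $x$ given by the $\phi^m(h_i)$. In general affine coordinates $(v,w)\in\CC^p\times\CC^r$ centered at $x$, the map $(u,w)$ is a finite germ of degree $\kappa=\mult_xH_m\le\kappa_m$. For a linear form $\ell$ of norm one in $v$, the characteristic polynomial $P(t;u,w)$ of $\ell$ with respect to this germ has coefficients that are Lipschitz, uniformly in $\ell$. Also $P(\ell(v);u(v,w),w)=0$. If $(v_1,w),\dots,(v_\kappa,w)$ are the points of the fiber over $(0,w)$, all of which lie on $H_m$, then
\[
\prod_{j=1}^\kappa|\ell(v-v_j)|=|P(\ell(v);0,w)|\le C|u(v,w)|\,.
\]
Averaging the logarithm over $\ell$ gives $\prod_j|v-v_j|\le C|u(v,w)|$, as required.
\end{proof}

\begin{definition}
Let $\Lim$ denote the limit in $n$ along a fixed nonprincipal ultrafilter on $\NN$. For a Zariski closed set $Y$ and $\eps>0$, set
\[
N_m(Y,\eps)=\{x:\dist(f^{n-m}(x),Y)<\exp(-\eps d^n)\}\,,
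\]
where the dependence on $n$ is suppressed, and define
\[
\nu_m(Y)=\sup_{\eps>0}\ \Lim\,\sigma_n(N_m(Y,\eps))\,.
\]
\end{definition}

\begin{theorem}\label{thm:criterion}
If $\nu_m(B_m)$ tends to zero as $m\to\infty$, then
\[
\Lim\,\la S_n-\omega_n^p\,,\,\psi\,\omega^r\ra=0
\]
for every continuous function $\psi$ on $\PP^k$.
\end{theorem}

\begin{proof}
We may assume that $\psi$ is smooth and $|\psi|\le1$. Fix $\eps,\eta>0$, and set $\rho=\exp(-\eps d^n)$.

\emph{Perturbing the equations.} Let $e_i=\deg h_i$. Choose forms $q_i$ of degree $e_i$ independently and uniformly from the balls $\{\sup\|q_i\|\le1\}$, and set $h_i'=h_i+\rho q_i$. Almost surely, the $h_i'$ form a regular sequence. Let $S^{(i)}$ be the normalized current of the scheme defined by $h'_1,\dots,h'_i$, with $S^{(0)}=1$. By the Poincar\'e-Lelong formula,
\[
S^{(p)}_n-\omega_n^p=\sum_{i=1}^p\frac1{e_id^n}\,\ddc\Big((\log\|h_i'\|\circ f^n)\,S_n^{(i-1)}\wedge\omega_n^{p-i}\Big)\,.
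\]
It follows that
\[
|\la S^{(p)}_n-\omega_n^p,\psi\,\omega^r\ra|\le Cd^{-n}\sum_{i=1}^p\int\big|\log\|h_i'\|\circ f^n\big|\ S_n^{(i-1)}\wedge\omega_n^{p-i}\wedge\omega^{r+1}\,.
\]
The $i$-th integral is against a probability measure that does not involve $q_i$. The value of $q_i$ at a unit vector has a bounded density, which is independent of the vector, so the expectation of the integrand at each point is at most $\log(1/\rho)+C$. Hence, for each large $n$, we can fix the $q_i$ so that the $h_i'$ define a complete intersection $H'$, whose normalized current $S'$ satisfies
\begin{equation}\label{eq:perturb}
|\la S'_n-\omega_n^p,\psi\,\omega^r\ra|\le C_\psi\,\eps\,,
\end{equation}
with $C_\psi$ independent of $\eps$ and $\eta$. It remains to compare $H_n$ with $H_n'$.

\emph{Good points.} Take $K$ as in Lemma~\ref{lem:jac}. Fix $m$ so large that the conclusion of that lemma holds, that $\nu_m(B_m)\le\eta$, and that $\eps d^m\ge10K\kappa_m$. Let $a$ be as in Lemma~\ref{lem:loj}, and set $F=f^{n-m}$ and $A=Kd^{n-m}$. Then $\rho\le e^{-10\kappa_mA}$. Call $x\in H_n$ \emph{good} if
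\[
J_{n-m}(x)>e^{-A}\qquad\text{ and }\qquad\dist(F(x),B_m)\ge e^{-A/a}\,.
\]
If $t_n$ is the $\sigma_n$-measure of the set of points that are not good, then $\Lim t_n\le2\eta$. We claim that, for large $n$ and good $x$,
\begin{equation}\label{eq:tube}
\dist(z,x)\le e^{-3A}\ \text{ and }\ \|h\|(f^n(z))\le2\rho\quad\implies\quad\dist(z,H_n)\le e^{-6A}\,.
\end{equation}
In a fixed finite atlas, the first and second derivatives of $F$ are at most $C^n=e^{o(A)}$. So the inverse of the differential of $F$ at $x$ has norm at most $e^{A+o(A)}$. By the inverse function theorem, $F$ is injective on the ball of radius $e^{-3A/2}$ about $x$, its inverse has Lipschitz constant at most $e^{A+o(A)}$, and the image contains the ball of radius $e^{-5A/2-o(A)}$ about $F(x)$. For $z$ as in \eqref{eq:tube}, the point $F(z)$ is within $e^{-3A+o(A)}$ of $F(x)$, and hence at distance at least $e^{-A/a}/2$ from $B_m$. Lemma~\ref{lem:loj} gives
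\[
\dist(F(z),H_m)\le(Ce^A\rho)^{1/\kappa_m}\le e^{-8A}\,.
\]
Applying the local inverse of $F$ to a nearest point of $H_m$ proves \eqref{eq:tube}.

\emph{Slicing.} Let $\delta=e^{-6A}$. By Lelong's lower bound for the volume of a variety in a ball, the set $\{\dist(-,H_n)\le\delta\}$ is covered by $Cd^{pn}\delta^{-2r}$ balls of radius $2\delta$. A random $p$-dimensional linear subspace $P$ of $\PP^k$ meets a given one of these with probability at most $C\delta^{2r}$. So, with probability at least $1-C/n$, the space $P$ meets at most $nd^{pn}$ of the balls, and meets $H_n$ and $H_n'$ properly.

Take such a $P$ and a good point $x\in P$, and let $\Omega$ be the connected component of $x$ in the open subset $\{\|h\|\circ f^n<2\rho\}$ of $P$. By \eqref{eq:tube}, a path in $\Omega$ that starts at $x$ and stays within $e^{-3A}$ of $x$ is covered by the balls meeting $P$, so its diameter is at most $4\delta nd^{pn}<e^{-4A}$. Therefore $\Omega$ lies within $e^{-4A}$ of $x$. For $0\le t\le1$, the forms $\phi^n(h_i+t\rho q_i)$ have no common zero on the boundary of $\Omega$. By Rouch\'e's theorem, the zero-cycles $P\cdot H_n$ and $P\cdot H_n'$ have the same degree on $\Omega$.

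These two cycles also have the same total degree. Their points can thus be matched so that each good point is within $e^{-4A}$ of its partner. Averaging over $P$, Crofton's formula gives
\[
|\la S_n-S_n',\psi\,\omega^r\ra|\le2t_n+o(1)\,.
\]
Together with \eqref{eq:perturb}, this bounds the absolute value of the limit in the theorem by $4\eta+C_\psi\eps$.
\end{proof}

\section{Points of large multiplicity}\label{sec:large}

Lemma~\ref{lem:mult} says that $B_m$ is small for the measures coming from the trace, whereas Theorem~\ref{thm:criterion} requires it to be small for $\nu_m$. We compare the two over one subvariety of $H$ at a time.

\begin{lemma}\label{lem:atoms}
There are unique numbers $a_m(W)\ge0$, indexed by the irreducible subvarieties of $\PP^k$, such that $\nu_m(Y)=\sum_{W\subseteq Y}a_m(W)$ for all closed $Y$. They have sum one, vanish unless $W\subseteq H_m$, and satisfy
\[
a_0(W)=\sum_{f^m(V)=W}a_m(V)\,.
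\]
\end{lemma}

\begin{proof}
Given closed sets $Y$ and $Y'$, \L ojasiewicz's inequality provides $c>0$ with
\[
N_m(Y\cap Y',\eps)\ \subseteq\ N_m(Y,\eps)\cap N_m(Y',\eps)\ \subseteq\ N_m(Y\cap Y',c\eps)
\]
for large $n$. Hence $\nu_m(Y\cup Y')+\nu_m(Y\cap Y')=\nu_m(Y)+\nu_m(Y')$. We are forced to set $a_m(W)=\nu_m(W)-\sup_{Y\subsetneq W}\nu_m(Y)$, and the formula for $\nu_m$ then follows by Noetherian induction. Next, $\nu_m(H_m)=\nu_m(\PP^k)=1$. Lastly, \L ojasiewicz's inequality also gives $\nu_m(f^{-m}(Y))=\nu_0(Y)$, so the final assertion follows from uniqueness.
\end{proof}

For an irreducible subvariety $W\subseteq H$, let $W_m'$ be the union of those components of $f^{-m}(W)$ that lie in $B_m$, and let $b_m(W)$ be the sum of $a_m$ over these components. Then
\[
\nu_m(B_m)=\sum_Wb_m(W)\qquad\text{ and }\qquad b_m(W)\le a_0(W)\,.
\]
By dominated convergence, Theorem~\ref{thm:criterion} applies as soon as $b_m(W)$ tends to zero for each $W$. Case (2) below rests on the argument of Chern, Levine, and Nirenberg, and case (3) on an analogue of Nevanlinna's first main theorem.

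\begin{lemma}\label{lem:key}
The sequence $b_m(W)$ tends to zero in each of the following cases:
\begin{enumerate}
\item $\dim W=r$;
\item $\dim W=0$;
\item $\dim W=r-1$, and each $H_m$ has a proper hyperplane section that is diffuse.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta_m$ be the proportion of the degree of the cycle $(f^m)^*[W]$ that is carried by $W_m'$. By \eqref{eq:fiber}, it is the mean of $\mu_{y,m}(W'_m)$ for the volume measure of $W$. So $\beta_m$ tends to zero by Lemma~\ref{lem:mult}.

(1) If $Y$ is the union of the components of $H_m$ not contained in $W_m'$, then $\sigma_n(f^{-(n-m)}(Y))\ge1-\beta_m$. Hence $b_m(W)\le1-\nu_m(Y)\le\beta_m$.

For the other two cases, let $\delta>0$ and set
\[
\xi(\delta)=\nu_0(W)-\Lim\,\sigma_n(N_0(W,\delta))\,.
\]
This tends to zero with $\delta$. Since $N_m(W_m',\eps)\subseteq N_0(W,\eps/2)$ for large $n$, we have
\begin{equation}\label{eq:shallow}
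\Lim\,\sigma_n\big(N_m(W'_m,\eps)\smallsetminus N_0(W,\delta)\big)\le\xi(\delta)\qquad\text{ for all }m\text{ and }\eps\,.
\end{equation}
It suffices to prove that $b_m(W)\le\xi(\delta)+C_\delta\beta_m$, with $C_\delta$ independent of $m$.

(2) Let $W=\{y\}$. Choose a ball about $y$ whose preimage under $f^m$ is a disjoint union of open neighborhoods of the individual points of $f^{-m}(y)$. Let $O$ be the preimage under $f^{n-m}$ of the union of those neighborhoods that meet $W_m'$. Then $\mu_{z,n}(O)\le\beta_m$ for all $z$. Set
\[
M=\delta d^n/(r+1)\,,\qquad u_j=\max(\log\dist(-,y),-jM)\,,\qquad\alpha^j=\omega+\ddc u_j\ge0\,,
\]
and let $O_j=\{x\in O:\dist(f^n(x),y)\le e^{-jM}\}$. For $j\ge1$ and large $n$, the function $\chi_j$ that equals $(u_j-u_{j+1})\circ f^n/M$ on $O$, and zero elsewhere, is continuous. It takes values in $[0,1]$, is supported in $O_j$, and equals $1$ on $O_{j+1}$. If $\Theta$ is a positive closed current of bidimension $(1,1)$, then
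\begin{align*}
(\Theta\wedge\omega)(O_{j+1})&\le\int\chi_j\,\Theta\wedge\omega_n-\int g_n\,\Theta\wedge\ddc\chi_j\\
&\le\Big(\Theta\wedge\big(\omega_n+C\delta^{-1}(\alpha^j_n+\alpha_n^{j+1})\big)\Big)(O_j)\,,
\end{align*}
where $C$ depends only on $f$. Starting from $\sigma_n(O_{r+1})$, apply this $r$ times, removing one factor $\omega$ each time. The measures that result have the form \eqref{eq:fiber}, so each gives $O$ mass at most $\beta_m$. Thus $\sigma_n(O_{r+1})\le(1+2C/\delta)^r\beta_m$. As $O_{r+1}$ contains $N_m(W_m',\eps)\cap N_0(W,\delta)$ for large $n$, the bound follows from \eqref{eq:shallow}.

(3) Fix a form $s_0$ that vanishes on $W$ but on no component of $H$, and set $s=\phi^m(s_0)$. Write the cycle of $H_m\cap\{s=0\}$ as $\Gamma+\Gamma'$, where $\Gamma$ is the part supported on $W_m'$. This cycle is the flat pull-back of that of $H\cap\{s_0=0\}$, so
\[
\deg\Gamma\le\beta_m\,d^m(\deg s_0)(\deg H_m)\,.
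\]
By prime avoidance, there is a form $q$, with $\deg q\ge\deg s$, that vanishes on no component of $W_m'$ and is a multiple of $s$ in the local ring of $H_m$ at the generic point of each component of $\Gamma'$. Let $\ell$ be a linear form for which $G=H_m\cap\{\ell=0\}$ is a proper diffuse section, and set $j=\deg q-\deg s$. For all but finitely many $\zeta\in\CC$, the form $q-\zeta s\ell^j$ cuts out on $H_m$ a cycle $\Gamma'+\Gamma_\zeta$ with $\Gamma_\zeta$ effective. The form $s\ell^j$ cuts out $\Gamma'+\Gamma+jG$.

Set $Q=q/(s\ell^j)$ and $N=n-m$. Apply \eqref{eq:slice}, with $H_m$ and $N$ in place of $H$ and $n$, to these two forms, and subtract. The terms involving $\Gamma'$ cancel, leaving
\begin{multline*}
d^{-N}\int\log|Q\circ f^N-\zeta|\rd\sigma_n=\frac{\deg\Gamma}{\deg H_m}D_N(\Gamma)+jD_N(G)\\
-\frac{\deg\Gamma_\zeta}{\deg H_m}D_N(\Gamma_\zeta)+d^{-N}\int\log|Q-\zeta|\rd\sigma_m\,.
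\end{multline*}
Here $D_N(\Gamma)$ is bounded by a constant depending only on $f$, the term $D_N(G)$ tends to zero, and $D_N(\Gamma_\zeta)\ge-C_0d^{-N}$. Averaging over $|\zeta|=1$ and dividing by $d^m$, we obtain
\begin{equation}\label{eq:poles}
\limsup_{n\to\infty}\ d^{-n}\int\log^+|Q\circ f^N|\rd\sigma_n\le C_1\beta_m\,,
\end{equation}
with $C_1$ independent of $m$.

Let $Y=W_m'\cap\{q=0\}$, and choose $a$ with $\dist(-,Y)^a\le C(\dist(-,W_m')+\|q\|)$. Given $\eps>0$, take $\eps'>0$ with $a\eps'<\min(\eps,\delta/2)$. For large $n$, on the set
\[
\big(N_m(W_m',\eps)\cap N_0(W,\delta)\big)\smallsetminus N_m(Y,\eps')
\]
we have $\|q\|\circ f^N\ge C^{-1}\exp(-a\eps'd^n)$ and $\|s\|\circ f^N\le C\exp(-\delta d^n)$. Hence $\log|Q\circ f^N|\ge\delta d^n/2$ on this set, and by \eqref{eq:poles} its measure is at most $2C_1\beta_m/\delta$ in the limit. Using \eqref{eq:shallow} and letting $\eps$ tend to zero, we get
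\[
\nu_m(W_m')\le\nu_m(Y)+\xi(\delta)+2C_1\beta_m/\delta\,.
\]
Finally, $b_m(W)\le\nu_m(W_m')-\nu_m(Y)$, since $Y$ contains no component of $W_m'$.
\end{proof}

The standing assumptions on $f$ and $H$ are dropped in the statement that follows.

\begin{theorem}\label{thm:main}
Let $f$ be an endomorphism of $\PP^k$ given by forms of degree $d\ge2$, and let $H$ be an admissible subvariety of pure codimension $p\ge1$. Suppose that $\dim H\le2$, or that $H$ is disjoint from the Zariski closure of the set of wild points. Then
\[
\lim_{n\to\infty}d^{-pn}(f^n)^*[H]=(\deg H)\,T^p\,.
\]
\end{theorem}

\begin{proof}
The operator $d^{-p}f^*$ is continuous and fixes $T^p$, and a point that is wild for an iterate of $f$ is wild for $f$. So we may pass to an iterate as in \S\,\ref{sec:fibers}.

Choose $p$ general forms of large degree vanishing on $H$. Away from $H$, their common zero set meets any finitely many given varieties properly. They therefore define an admissible complete intersection, whose components include those of $H$. If $H$ misses the closure of the wild points, then that closure has dimension less than $p$, and the complete intersection misses it too. By Lemma~\ref{lem:defect}, it is enough to prove the following assertion: \emph{an admissible complete intersection $H$ is diffuse if it has dimension $r\le2$, or if it contains no wild point.}

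These hypotheses pass to each $H_m$, and to each section of $H_m$ by a form that vanishes on no component of $H_m\cap E$ for any special $E$. By induction on $r$, all such sections are diffuse when $r\ge1$. This applies, in particular, to general hyperplane sections.

We claim that, for a suitable choice of the $\kappa_m$, the sequence $b_m(W)$ tends to zero for each irreducible $W\subseteq H$. If $r\le2$, take $\kappa_m=\lceil d^{m/2}\rceil$; Lemma~\ref{lem:key} then covers every $W$.

Suppose instead that $H$ contains no wild point. For each special $E$ of codimension at least two, pick a point on each component of $H\cap E$. By \eqref{eq:mult}, we can choose $\kappa_m\ge d^{m/2}$, with $\kappa_m=o(d^m)$, so that $B_m$ contains no preimage under $f^m$ of these finitely many points. By flatness, each component of $H_m\cap E$ maps onto a component of $H\cap E$, and so is not contained in $B_m$. In view of Lemma~\ref{lem:key}, we may assume that $\dim W\le r-2$. Then $W_m'$ contains no component of $H_m\cap E$ for any special $E$: if $E$ has codimension at most one, this holds for reasons of dimension. Choose a form $s$ of positive degree, with $\|s\|\le1$, that vanishes on $W_m'$ but on none of these components. The section $H_m\cap\{s=0\}$ is diffuse, so Lemma~\ref{lem:slice}, applied to $H_m$, gives
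\[
\lim_{n\to\infty}d^{-n}\int\log\|s\|\circ f^{n-m}\rd\sigma_n=0\,.
\]
Since $\|s\|\le C\dist(-,W_m')$, it follows that $\nu_m(W_m')=0$, and hence that $b_m(W)=0$. This proves the claim.

Thus Theorem~\ref{thm:criterion} applies, whichever ultrafilter was chosen. As the $g_n$ converge uniformly, the numbers $\la S_n-\omega_n^p,g_n\omega^r\ra$ tend to zero. If $r=0$, these are the defects of $S$. If $r\ge1$, then $\Psi_n^r=g_n\omega^r+\omega_n\wedge\Psi_n^{r-1}$, so
\[
D_n(S)=\la S_n-\omega_n^p,g_n\omega^r\ra+D_n(S\wedge\omega)\,.
\]
The last term tends to zero by Lemma~\ref{lem:slice}, applied to a general linear form.
\end{proof}

Part (2) of Theorem~\ref{thm:intro} is contained in Theorem~\ref{thm:main}. So is part (3), since the wild points lie in the finitely many special varieties of codimension at least two. If $k\le4$, then either $\dim H\le2$, or $H$ is a hypersurface and \cite[Theorem~1.1]{DS08} applies; this gives part (1).

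\section{Examples}

Let $d\ge3$ and $P(z)=z^{d-1}(z-1)$. Every point of $\CC$ has an infinite backward orbit under $P$, and the $m$-th iterate of $P$ has local degree $(d-1)^m$ at the origin. The first example shows that the sets $B_m$ can be nonempty for all large $m$, whatever the choice of the $\kappa_m$.

\begin{example}
Let $f$ be the extension to $\PP^k$ of the map
\[
(z_1,\dots,z_k)\longmapsto(P(z_1),\dots,P(z_k))\,.
\]
The backward orbit of each point of $\CC^k$ is Zariski dense, and $f$ restricts to the $d$-th power map on the hyperplane at infinity. So the proper special varieties are this hyperplane and its coordinate subspaces. At a point $x$ at infinity, $\deg_xf^m=d^{mc(x)}$. Hence there are no wild points, and Conjecture~\ref{conj} holds for $f$ in every codimension. Note that each $H$ of positive dimension meets the closure of the invariant hyperplane $z_1=0$, along which $f^m$ has local degree at least $(d-1)^m$.

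For $k=3$, the line $H$ given by $z_1=z_2=z_3$ is admissible, and $H_m$ has multiplicity $(d-1)^{2m}\ge d^m$ at the origin.
\end{example}

Wild points do occur, so the first case of Theorem~\ref{thm:main} is not contained in the second.

\begin{example}
Let $f$ be the extension to $\PP^4$ of the map
\[
(z_1,z_2,z_3,z_4)\longmapsto(P(z_1),P(z_2),z_3^d,z_4^d)\,.
\]
The plane $z_3=z_4=0$ is totally invariant, and the backward orbit of the origin is Zariski dense in it. So $c(0)=2$, and the origin is wild since $\deg_0f^m=(d-1)^{2m}d^{2m}$. Theorem~\ref{thm:main} nevertheless applies to every admissible surface through the origin, for instance to a general plane through that point.
\end{example}

\end{document}
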